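\documentclass{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\Run}{\textsc{Run}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\poly}{poly}

\title{Polynomial Pass Lower Bounds for Deterministic\\ Streaming Matchings via Reversible Pebbling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that deterministic streaming algorithms for $(1+\eps)$-approximate maximum matching need $\eps^{-1/3+o(1)}$ passes, even on bipartite graphs and even if they only estimate the size of the matching. The bound is unconditional and allows $n\cdot\poly(\log n,1/\eps)$ space. It holds whenever $\log(1/\eps)=o(\sqrt{\log n/\log\log n})$. Consequently, paying factors of $\log n$ in the number of passes cannot remove the polynomial dependence on $1/\eps$. Earlier lower bounds, which also cover randomized algorithms, are logarithmic in $1/\eps$.

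Our hard graphs contain a long chain of hidden choices, each of which reveals the next. A vertex has room to record only $O(\log n)$ such choices. We get past this limit by laying out the graph according to Bennett's reversible pebbling strategy.
\end{abstract}

\section{Introduction}

A matching in an $n$-vertex graph $G$ is a set of pairwise disjoint edges, and $\mu(G)$ denotes the largest size of a matching. A matching is \emph{$(1+\eps)$-approximate} if it has at least $\mu(G)/(1+\eps)$ edges. In the semi-streaming model~\cite{FKMSZ05}, an algorithm looks for such a matching by reading the list of edges several times, with memory nearly linear in $n$. It is customary to allow $n\cdot\poly(\log n,1/\eps)$ space, and the cost to be minimized is the number of passes.

One line of work keeps the number of passes independent of $n$. McGregor~\cite{McG05} gave the first such algorithm, with a dependence on $1/\eps$ that is at least exponential. For general graphs, Fischer, Mitrovi\'c, and Uitto~\cite{FMU22} obtained $O(\eps^{-19})$ passes, and Mitrovi\'c, Mukherjee, Sankowski, and Sheu~\cite{MMSS25} obtained $O(\eps^{-6})$. The exponent has since dropped to $4$~\cite{IKY25} and to $2$~\cite{Ter26,Che26}, which matches the bound for bipartite graphs~\cite{ALT21}. All of these polynomial bounds are achieved by deterministic algorithms.

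A second line of work accepts a factor of $\log n$ in return for a smaller exponent. It gives $O(\eps^{-1}\log n)$ passes~\cite{AG18,Ass24}, and $O(\eps^{-1}\log n\log(1/\eps))$ passes deterministically on bipartite graphs~\cite{AJJST22}. Assadi~\cite{Ass24} conjectured that the right answer may be much smaller than $1/\eps$.

The known lower bounds leave room for an exponential improvement. For constant $\eps$ they give $\Omega(\log(1/\eps))$ passes~\cite{AS23,LNNS26}, and even for exact matching they give only $\Omega(\log n/\log\log n)$ passes~\cite{GO16}. They are thus consistent with an algorithm that halves its error every $\poly(\log n)$ passes. This paper addresses the following question.
\begin{center}
\emph{Can the exponent of $1/\eps$ be brought down to zero,\\ if factors of $\log n$ are free and the space may grow polynomially with $1/\eps$?}
\end{center}

\subsection{Our contribution}

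For deterministic algorithms the answer is no.

\begin{theorem}\label{thm:main}
For every $\eta\in(0,1/3)$ there is $c>0$ such that the following holds for all even $n\ge4$ and all $\eps$ with
\[
2^{-c\sqrt{\log n/\log\log n}}\le\eps\le c .
\]
Let $\cA$ be a deterministic streaming algorithm that distinguishes $n$-vertex bipartite graphs with a perfect matching from those with $\mu(G)\le(1-\eps)n/2$. If $\cA$ uses at most
\[
n^{1+c/(\log(1/\eps)\log\log n)}
\]
bits of memory, then it makes more than $\eps^{-1/3+\eta}$ passes.
\end{theorem}

The hard streams present each edge once, in the same order in every pass. The size of a $(1+\eps)$-approximate matching separates the two cases, so the theorem applies both to finding a matching and to estimating $\mu(G)$. Table~\ref{tab:prior} compares it with earlier work.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|c|}
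\hline
Reference & Passes & Accuracy & Size only & Unconditional & Randomized\\ \hline
\cite{GO16} & $\Omega(\log n/\log\log n)$ & exact & Yes & Yes & Yes\\ \hline
\cite{AS23} & $\Omega(\log(1/\eps))$ & constant $\eps$ & Yes & No & Yes\\ \hline
\cite{LNNS26} & $\Omega(\log(1/\eps))$ & constant $\eps$ & No & Yes & Yes\\ \hline\hline
Theorem~\ref{thm:main} & $\eps^{-1/3+o(1)}$ & $\eps\ge2^{-(\log n)^{0.499}}$ & Yes & Yes & No\\ \hline
\end{tabular}
\caption{Pass lower bounds for semi-streaming matching. ``Size only'' and ``Randomized'' indicate whether the bound covers algorithms that only report the size, and algorithms that use randomness.}
\label{tab:prior}
\end{table}

Two features of the theorem are needed to answer our question. First, $1/\eps$ may exceed every power of $\log n$. A lower bound for constant $\eps$, however large, says nothing about algorithms that may spend $\log n$ passes. Second, the space may exceed $n/\eps^{C}$ for every constant $C$. Such a bound cannot be obtained from disjoint copies of a hard instance for exact matching: copies with $1/\eps$ vertices each have $O(n/\eps)$ edges in total, and they fit in memory.

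\paragraph{Implications.}
The theorem has the following two consequences.

\begin{corollary}\label{cor:polylog}
Let $\gamma<1/3$. No deterministic algorithm with $n\cdot\poly(\log n,1/\eps)$ space computes a $(1+\eps)$-approximate matching in $O\bigl(\eps^{-\gamma}\cdot2^{(\log n)^{0.49}}\bigr)$ passes for all $\eps$. In particular, $\poly(\log n,\log(1/\eps))$ passes do not suffice.
\end{corollary}

\begin{corollary}\label{cor:exact}
A deterministic algorithm with $n\cdot\poly(\log n)$ space needs $2^{\Omega(\sqrt{\log n/\log\log n})}$ passes to decide whether a bipartite graph has a perfect matching.
\end{corollary}

For the first, take $\eta<1/3-\gamma$ and $\log(1/\eps)=(\log n)^{0.495}$. For the second, take the smallest $\eps$ that the theorem allows.

\paragraph{What is not proved.}
Our adversary relies on the algorithm being deterministic, and it fails against random fingerprints. We prove nothing about randomized algorithms. We also do not prove that the exponent $1/3$ is optimal, and we do not settle whether $O(1/\eps)$ passes suffice independently of $n$, which is Open question~1 of~\cite{Ass24}.

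\subsection{Related work}

Ruzsa--Szemer\'edi graphs, whose edges split into many large induced matchings, were introduced to streaming lower bounds by Goel, Kapralov, and Khanna~\cite{GKK12}. For one pass, this direction led to the optimality of the greedy algorithm~\cite{AJX26}. For several passes, Assadi and Sundaresan~\cite{AS23} proved their bound under a hypothesis on the density of these graphs. Liu, Naidu, Nguyen, and Sundaresan~\cite{LNNS26} removed the hypothesis for algorithms that output a matching. Directed reachability needs $n^{2-o(1)}$ space in two passes~\cite{AR20} and even in $o(\sqrt{\log n})$ passes~\cite{CKPSSY21}. On the positive side, exact bipartite matching has a randomized semi-streaming algorithm with $n^{2/3+o(1)}$ passes~\cite{HLMT26}.

We build on three known ideas. Our registers are a Gaussian variant of the construction of Ruzsa--Szemer\'edi graphs from nearly orthogonal vectors, due to Fischer et al.~\cite{FLNRRS02}. Our schedule is a variant of Bennett's simulation of a long computation in small reversible space~\cite{Ben89}. Reversible pebbling also appears in monotone lower bounds for connectivity~\cite{Pot10}. Our adversary uses the fact that a deterministic protocol cannot cheaply verify that many players hold equal inputs. Chakrabarti and Kale~\cite{CK16} used this fact to prove streaming lower bounds, including one for matching size.

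\subsection{Organization}

Section~\ref{sec:prelim} fixes the model, and Section~\ref{sec:overview} explains the ideas. Section~\ref{sec:construction} builds the instances, and Section~\ref{sec:correctness} analyzes their disjoint paths. Section~\ref{sec:passes} presents the adversary and proves Theorem~\ref{thm:main}. The appendix constructs the registers.

\section{Preliminaries}\label{sec:prelim}

Logarithms are base two, and $[K]=\{1,\dots,K\}$. The \emph{density} of a subset of a finite set is the fraction of elements that it contains.

\subsection{Streaming model}

An algorithm with $S$ bits of memory has at most $2^S$ states, which include any counters that it keeps. Its next state is an arbitrary function of its current state and of the next edge or end-of-pass symbol. Its answer is a function of its last state. Running time is not restricted.

\subsection{Layered networks and matchings}

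A \emph{layered network} $H$ is a digraph whose vertices are split into layers $0,\dots,L$ and whose arcs go from each layer to the next. Let $\kappa(H)$ be the maximum number of vertex-disjoint paths from the first layer to the last. By Menger's theorem, $\kappa(H)$ is also the minimum size of a vertex set that meets all such paths.

For an integer $g\ge0$, define a bipartite graph $G(H,g)$ as follows. Each vertex $v$ of $H$ becomes an edge $v^-v^+$, and each arc $(u,v)$ becomes an edge $u^+v^-$. There are $g$ \emph{sources}, adjacent to $v^-$ for all $v$ in the first layer, and $g$ \emph{sinks}, adjacent to $v^+$ for all $v$ in the last layer.

\begin{lemma}\label{lem:matching}
If $H$ has $N$ vertices, then $G(H,g)$ has $2(N+g)$ vertices and $\mu(G(H,g))=N+\min\{g,\kappa(H)\}$.
\end{lemma}

\begin{proof}
The edges $v^-v^+$ form a matching of size $N$. An augmenting path for it consists of a source, a path of $H$ from the first layer to the last, and a sink. Hence the maximum number of vertex-disjoint augmenting paths is $\min\{g,\kappa(H)\}$. For any matching, this maximum is the difference between $\mu$ and the size of the matching.
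\end{proof}

\subsection{Dense subsets of products}

\begin{lemma}\label{lem:projection}
Let $\cZ\subseteq\Omega_1\times\dots\times\Omega_r$ have density at least $e^{-x}$, and let $y>0$. At most $x/y$ of the projections of $\cZ$ to the factors have density at most $e^{-y}$.
\end{lemma}

\begin{proof}
The set $\cZ$ is contained in the product of its projections, so the product of their densities is at least $e^{-x}$.
\end{proof}

\section{Overview of Our Approach}\label{sec:overview}

By Lemma~\ref{lem:matching}, it suffices to build two layered networks that the algorithm cannot tell apart and whose values of $\kappa$ differ by $\Omega(\eps n)$.

\subsection{A chain of hidden choices}

Think of a vertex as containing a point of a high-dimensional space, which we call a \emph{register}. There are $K$ nearly orthogonal directions, and an arc moves the point along one of them. One direction, called the \emph{key}, is special. Suppose that a path enters a layer low in the direction of the key and has to leave it high. Then it must move along the key. All other arcs are decoys, and a path that takes a decoy is \emph{late}.

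The arcs that move along the key can also place a second register low in the direction of a second key, and so on. This gives a chain of keys $J_1,J_2,\dots$. To learn $J_{t+1}$, an algorithm has to inspect the arcs belonging to $J_t$. If $K$ is large, it cannot afford to do so for all directions at once. It therefore learns only a few keys per pass.

Each register has at least $K$ values, and the number of vertices is the product of the register sizes. With one register per key, the chain has length $O(\log n)$. We cannot simply reuse an old register, because it is the only record of which paths are late.

\subsection{Reusing registers (Sections~\ref{sec:construction} and~\ref{sec:correctness})}

The register of key $t+1$ can be released after a filter has removed the paths that are late in it. A filter in plain view would reveal $J_{t+1}$. We therefore hide the filter among the arcs that move along $J_t$. A path can avoid it by taking a decoy, but then the path is late for key $t$. The resulting invariant is the following.

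\begin{quote}
(Informal version of Lemma~\ref{lem:cut}) Once a path takes a decoy, it is always late for some key that still holds a register.
\end{quote}

Thus key $t+1$ can acquire or release a register only while key $t$ holds one. These are the rules of reversible pebbling. With $D$ levels of recursion and $s$ checkpoints per level, Bennett's strategy reaches about $s^D$ keys using about $sD$ registers and $(2s)^D$ moves. Each move becomes one layer.

It remains to ensure that the paths that are never late fill a large part of each layer. A waiting checkpoint keeps its register in a region of measure $1-O(1/s)$, so all the waiting checkpoints of a level together cost only a constant factor. At most two checkpoints per level are not waiting, and each of these costs a factor of about $s$. For large constant $s$, the paths therefore fill about an $s^{-2D}$ fraction of each of about $s^D$ layers. This gives $\eps\approx s^{-3D}$ for a chain of about $s^D$ keys, which explains the exponent $1/3$.

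\subsection{The adversary (Section~\ref{sec:passes})}

For every possible value of a key and every candidate for the next key, the stream contains a sparse set of arcs from each of many players. If all players use the same tails, these arcs can carry very few paths. If the players use well-spread tails, they can carry many. The adversary pretends for as long as possible that all players agree. At the last moment, it spreads the tails of one candidate without changing any memory state that the algorithm has been in. This determines the next key.

\subsection{Comparison with \cite{AS23,LNNS26}}

The constructions of~\cite{AR20,CKPSSY21,AS23} also surround a Ruzsa--Szemer\'edi graph by two gadgets that select a hidden matching. In~\cite{LNNS26}, smaller hard instances are placed inside the edges of such a graph. In both~\cite{AS23} and~\cite{LNNS26}, one level of recursion adds one pass and costs a constant factor in $\eps$, so the bound is logarithmic. In our construction a level also costs a constant factor in $\eps$, but it \emph{multiplies} the number of passes by $s-1$.

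\section{The Hard Instances}\label{sec:construction}

Fix integers $s\ge3$, $D\ge1$, and $K\ge16$. We describe registers, a schedule for using them, the arcs defined by this schedule, and finally the stream.

\subsection{Registers}

\begin{lemma}[Registers]\label{lem:register}
There are a finite set $X$ with $\log|X|=O_s(\log K\log\log K)$, an integer $\Lambda=s^{1+o(1)}$ that depends only on $s$, and closed intervals $I_0,\dots,I_4$ with $\min I_{a+1}=\max I_a+2$, such that the following holds. For each $j\in[K]$ there are a function $h_j:X\to\mathbb R$ and a random sequence $(x_0,\dots,x_4)\in X^5$, called a \emph{$j$-trajectory}, satisfying:
\begin{itemize}
\item[(R1)] Always, $h_j(x_a)\in I_a$ for all $a$.
\item[(R2)] Always, $|h_i(x_a)-h_i(x_b)|<2$ for all $i\ne j$ and all $a,b$.
\item[(R3)] For all $x\in X$ and all $a$, we have $\Pr[x_a=x]\le\Lambda/|X|$ and $\Pr[x_2=x]\le(1-1/s)^{-2}/|X|$.
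\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app:register}. By (R3), the middle point $x_2$ is almost uniform. This is where checkpoints will wait.

\subsection{The schedule}

\emph{Keys} are the integers $0,1,2,\dots$. Each positive key is either \emph{open} or \emph{closed}. An open key has a \emph{position}, which is set to $0$ whenever the key is opened. Key $0$ is always available. It has no position, and it does not count as open.

A \emph{move} has a \emph{source} $t$, which is key $0$ or an open key. It opens or closes its \emph{target}, key $t+1$. If $t\ge1$, it also \emph{advances} $t$, that is, it increases the position of $t$.

\begin{definition}[Runs]
Let $k_0=1$ and $k_d=(s-1)k_{d-1}+2$. The sequences of moves $\Run_d(t,+)$ and $\Run_d(t,-)$, of \emph{depth} $d$, respectively open and close key $t+k_d$. A run of depth $0$ is a single move with source $t$, which advances $t$ by $2$. A run of depth $d\ge1$ has \emph{checkpoints} $c_i=t+1+(i-1)k_{d-1}$ for $i\in[s]$, and consists of the following steps.
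\begin{enumerate}
\item Key $t$ opens $c_1$.
\item $\Run_{d-1}(c_i,+)$ is performed for $i=1,\dots,s-1$.
\item Key $c_s$ opens or closes $c_s+1=t+k_d$, according to the sign of the run.
\item $\Run_{d-1}(c_i,-)$ is performed for $i=s-1,\dots,1$.
\item Key $t$ closes $c_1$.
\end{enumerate}
Each of the moves in Steps 1, 3, and 5 advances its source by $1$.
\end{definition}

The \emph{schedule} starts with all positive keys closed and performs $\Run_D(0,+)$ followed by $\Run_D(0,-)$. Let $L$ be its number of moves, and put $k=k_D-1$. Its sources lie in $\{0,\dots,k\}$. \emph{Time $\ell$} is the moment after $\ell$ moves.

There are $R=sD+1$ registers. While it is open, checkpoint $c_i$ of a run of depth $d$ holds register $(d,i)$. The remaining register is for key $k+1$.

\begin{lemma}[Properties of the schedule]\label{lem:schedule}
\leavevmode
\begin{itemize}
\item[(S1)] All moves are legal, all positions lie in $\{0,\dots,4\}$, and no key is open at time $L$.
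\item[(S2)] At all times, the open keys hold distinct registers, and at most $2D+1$ of them have a position other than $2$.
\item[(S3)] Key $k$ is the source of some move, and $(s-1)^D\le k\le L\le2(2s+1)^D$.
\end{itemize}
\end{lemma}

We prove this in Section~\ref{sec:proof-schedule}.

\subsection{Slots}

Let $V_0,\dots,V_L$ be disjoint copies of $X^R$, and put $W=|X|^R$. A vertex of $V_\ell$ lists the contents of all registers at time $\ell$.

\begin{definition}[Slots and weights]\label{def:slot}
Let move $\ell$ have source $t$, and let $j,j'\in[K]$. Draw an arc $(v,v')\in V_{\ell-1}\times V_\ell$ by choosing its registers independently, as follows.
\begin{itemize}
\item If $t\ge1$ and the move advances $t$ from $a$ to $b$, the register of $t$ changes from $x_a$ to $x_b$, where $x$ is a $j$-trajectory.
\item Let $x'$ be a $j'$-trajectory. If the move opens $t+1$, the register of $t+1$ changes from an independent uniform value to $x'_0$. If the move closes $t+1$ at position $a'$, this register changes from $x'_{a'}$ to an independent uniform value.
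\item Every other register has a uniform value, which is the same in $v$ and $v'$.
\end{itemize}
The \emph{slot} $\sigma=(t,j,j')$ consists of all arcs that have positive probability in this experiment, over all moves with source $t$. Its \emph{level} is $t$. The \emph{weight} $\pi_\sigma(e)$ of an arc $e$ of $\sigma$ is its probability in the experiment for its move.
\end{definition}

\begin{definition}[True slots and decoy slots]
An \emph{assignment} is a sequence $J=(J_0,\dots,J_{k+1})$ of values in $[K]$. Its \emph{true slots} are $(t,J_t,J_{t+1})$ for $0\le t\le k$. Its \emph{decoy slots} are all slots $(t,j,j')$ with $t\ge1$ and $j\ne J_t$.
\end{definition}

\subsection{The stream}\label{sec:stream}

Let $n$ be the desired number of vertices and $S\ge1$ the memory of the algorithm. Table~\ref{tab:parameters} sets the remaining parameters, including $K$. This is not circular, since $L$ and $\Lambda$ do not depend on $K$.

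\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|c|}
\hline
Parameter & Role & Value\\ \hline
$\Gamma$ & size of a layer divided by the flow value & $\Lambda^{2D+1}16^{D+1}$\\ \hline
$\Delta$ & size of the network divided by the flow value & $(L+1)\Gamma$\\ \hline
$q$ & number of candidates for the next key & $10^6\Delta^7\lceil S/n\rceil$\\ \hline
$K$ & number of values of a key & $q^3$\\ \hline
$M$ & sparsity of the arcs of one player & $4q\Delta$\\ \hline
$P$ & number of players per level & $12M\Delta^2$\\ \hline
$B$ & number of copies of each vertex & $\lfloor n/(4(L+1)W)\rfloor$\\ \hline
$N$ & number of vertices of the network & $(L+1)WB$\\ \hline
\end{tabular}
\caption{Parameters of the construction.}
\label{tab:parameters}
\end{table}

We assume that
\begin{equation}\label{eq:size}
B\ge\max\{4M\Delta W,\;KqP\},
\end{equation}
and verify this in Section~\ref{sec:proof-main}. It implies $n/8\le N\le n/4$. Also, $k\le\Delta$ by (S3).

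The network $H$ has layers $V_\ell\times\mathbb Z_B$. Each level $t$ contributes arcs in one of two ways. Given an assignment, level $t$ is \emph{plain} if its arcs are $((v,z),(v',z))$ for all arcs $(v,v')$ of its true slot and all $z\in\mathbb Z_B$. Otherwise its arcs are supplied by $P$ players of its own, as we now describe.

Identify $[K]$ with the strings of length three over $[q]$. A value $j'$ \emph{follows} $j$ if the first two letters of $j'$ are the last two letters of $j$. The \emph{row} $(t,j)$ consists of the $q$ slots $(t,j,j')$ in which $j'$ follows $j$. The players of level $t$ use only the $Kq$ slots in its rows.

\begin{definition}[Selections and players]
A \emph{selection} for level $t$ specifies, for each of these slots $\sigma$ and each arc $e$ of $\sigma$, a list of
\[
m_{\sigma,e}=\lfloor BW\pi_\sigma(e)/M\rfloor
\]
elements of $\mathbb Z_B$, with repetitions allowed. Let $\Omega_t$ be the set of all selections. Fix pairwise distinct shifts $\delta(\sigma,r)\in\mathbb Z_B$, one for each such slot $\sigma$ and each $r\in[P]$; this is possible by~\eqref{eq:size}.

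Each player holds a selection. For each slot $\sigma$, each arc $e=(v,v')$ of $\sigma$, and each distinct $z$ in its list for $(\sigma,e)$, player $r$ inserts the arc
\[
\bigl((v,z),\,(v',z+\delta(\sigma,r))\bigr).
\]
It inserts its arcs in lexicographic order.
\end{definition}

Different levels use different moves, and the shifts within a level are distinct. Hence no arc of $H$ is inserted twice.

For disjoint sets $U,U'$ of vertices of $H$ and an arc $e=(v,v')$ of a slot $\sigma$, let $\rho_{\sigma,e}(U,U')$ be the fraction of pairs $(z,r)\in\mathbb Z_B\times[P]$ with $(v,z)\in U$ and $(v',z+\delta(\sigma,r))\in U'$.

\begin{definition}[Thin slots and thick slots]
A slot $\sigma$ is \emph{thin} if all $P$ players have the same lists for it. It is \emph{thick} if, for all disjoint $U,U'$ with
\begin{equation}\label{eq:thick}
\sum_{e\in\sigma}m_{\sigma,e}\,\rho_{\sigma,e}(U,U')\ge3N/P,
\end{equation}
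some arc inserted for $\sigma$ goes from $U$ to $U'$.

Level $t$ \emph{realizes} an assignment $J$ if it is plain, or if $J_{t+1}$ follows $J_t$, the true slot is thick, and all other slots of row $(t,J_t)$ are thin.
\end{definition}

This definition places no condition on the other rows.

\section{Correctness}\label{sec:correctness}

The aim of this section is to show that the last true slot controls the number of disjoint paths.

\begin{theorem}[The gap]\label{thm:gap}
Let $J$ be an assignment. Suppose that level $0$ is plain and that levels $1,\dots,k-1$ realize $J$.
\begin{itemize}
\item[(i)] If level $k$ realizes $J$, then $\kappa(H)\ge N/(2\Delta)$.
\item[(ii)] If level $k$ is supplied by players and all slots of row $(k,J_k)$ are thin, then $\kappa(H)\le N/(4\Delta)$.
\end{itemize}
\end{theorem}

The proof uses two facts about the slots on $V_0,\dots,V_L$. Both hold for every assignment.

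\begin{lemma}[True slots carry a large flow]\label{lem:flow}
The true slots support a flow $f$ of value $W/\Gamma$ from $V_0$ to $V_L$. At most one unit passes through each vertex, and $f(e)\le W\pi_\sigma(e)$ for each arc $e$ of a true slot $\sigma$.
\end{lemma}

\begin{lemma}[Decoys do not help]\label{lem:cut}
The union of all decoy slots and the true slots of levels $0,\dots,k-1$ contains no path from $V_0$ to $V_L$.
\end{lemma}

They are proved in Sections~\ref{sec:proof-flow} and~\ref{sec:proof-cut}.

\subsection{The gap (Proof of Theorem~\ref{thm:gap})}

\paragraph{Part (i).}
We lift the flow $f$ of Lemma~\ref{lem:flow} to the vertex set of $H$. Let $e=(v,v')$ be an arc of a true slot $\sigma$. If its level is plain, send $f(e)$ from $(v,z)$ to $(v',z)$ for every $z$. Otherwise, send $f(e)/P$ from $(v,z)$ to $(v',z+\delta(\sigma,r))$ for every $z$ and $r$, whether or not that arc is present in $H$. In both cases, each copy of $v$ sends $f(e)$ and each copy of $v'$ receives $f(e)$. The lifted flow therefore has value $BW/\Gamma=N/\Delta$, and at most one unit passes through each vertex.

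Let $C$ be a set of $\kappa(H)$ vertices that meets all paths of $H$ from the first layer to the last. Let $U$ be the set of vertices reachable from the first layer in $H-C$, and let $U'$ be the set of the other vertices of $H-C$. No arc of $H$ goes from $U$ to $U'$. Every path of the lifted flow meets $C$ or steps from $U$ to $U'$. Hence $N/\Delta\le\kappa(H)+F$, where $F$ is the amount of lifted flow from $U$ to $U'$.

Plain levels contribute nothing to $F$, since their flow uses arcs of $H$. At any other level, the true slot $\sigma$ is thick, so~\eqref{eq:thick} fails for $U,U'$. Its contribution is
\[
\sum_{e\in\sigma}Bf(e)\,\rho_{\sigma,e}(U,U')
\le\sum_{e\in\sigma}M(m_{\sigma,e}+1)\,\rho_{\sigma,e}(U,U')
\le\frac{3MN}{P}+M|\sigma|.
\]
There are at most $k$ such levels, and the true slots have at most $LW^2$ arcs in total. Using $k\le\Delta$, $P=12M\Delta^2$, and~\eqref{eq:size}, we get
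\[
F\le\frac{3kMN}{P}+MLW^2\le\frac{N}{4\Delta}+\frac{N}{4\Delta}.
\]
Thus $\kappa(H)\ge N/(2\Delta)$.

\paragraph{Part (ii).}
Consider the rows $(t,J_t)$ of the levels that are not plain. Apart from the true slots of levels below $k$, all their slots are thin. Let $C$ be the set of tails of the arcs inserted for these thin slots. For one move and one thin slot, all players use the same tails, and there are at most $BW/M$ of them. Therefore
\[
|C|\le L\cdot q\cdot BW/M\le N/(4\Delta).
\]
Every arc of $H-C$ is a copy of an arc in a decoy slot or in a true slot of level below $k$. By Lemma~\ref{lem:cut}, $H-C$ has no path from the first layer to the last. \qed

\subsection{Properties of the schedule (Proof of Lemma~\ref{lem:schedule})}\label{sec:proof-schedule}

We prove the following statement by induction on $d$. Suppose that when $\Run_d(t,\pm)$ starts, all keys strictly between $t$ and $t+k_d$ are closed, and $t$ is key $0$ or is open at position $0$ or $2$. Suppose also that key $t+k_d$ is closed if the sign is $+$, and open if the sign is $-$. Then all moves of the run are legal and keep positions in $\{0,\dots,4\}$. Its net effect is to advance $t$ by $2$, and either to open $t+k_d$ at position $0$ or to close it.

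This is immediate for $d=0$, so let $d\ge1$. Step~1 opens $c_1$. By induction, the $i$-th run of Step~2 takes $c_i$ from position $0$ to $2$ and opens $c_{i+1}$. Step~3 takes $c_s$ to position $1$. The run from $c_i$ in Step~4 takes $c_i$ from position $2$ to $4$ and closes $c_{i+1}$. Step~5 closes $c_1$. Steps~1 and~5 together advance $t$ by $2$. This completes the induction and proves (S1).

The same description shows that, at any time during a run, its open checkpoints are $c_1,\dots,c_i$ for some $i$, and that all but the last two of them are at position $2$. Every open key other than $k+1$ is a checkpoint of a run in progress. At most one run of each depth is in progress. This proves (S2).

Step~3 of $\Run_D(0,+)$ has source $k$. A run of depth $d$ has $L_d$ moves, where $L_0=1$ and $L_d=2(s-1)L_{d-1}+3$. The two recurrences give $(s-1)^D<k_D\le L_D\le(2s+1)^D$. Since $L=2L_D$, this proves (S3). \qed

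\subsection{True slots carry a large flow (Proof of Lemma~\ref{lem:flow})}\label{sec:proof-flow}

We draw a random path $v_0,\dots,v_L$ by following the schedule. Initially all registers are independent and uniform. Whenever a key $t$ is opened, draw a fresh $J_t$-trajectory $x$. While $t$ is at position $a$, its register holds $x_a$. When $t$ is closed, its register receives a fresh uniform value.

The histories of different registers are independent. At a given time, a register that no key holds is uniform. By (R3) and (S2), the probability that any given $r$ registers have given values is at most
\[
\Lambda^{2D+1}(1-1/s)^{-2R}\,|X|^{-r}\le\Gamma\,|X|^{-r}.
\]
Here we used $(1-1/s)^{-s}\le4$ and $R\le s(D+1)$. In particular, the path visits each vertex with probability at most $\Gamma/W$.

Now consider a move, and let $\sigma$ be the true slot of its level. The registers of its source and target change exactly as in Definition~\ref{def:slot}. The other registers do not change, and their joint distribution is at most $\Gamma$ times the uniform one. Hence the path uses only arcs of $\sigma$ in this move, and it uses an arc $e$ with probability at most $\Gamma\pi_\sigma(e)$. Multiplying the distribution of the path by $W/\Gamma$ gives the required flow. \qed

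\subsection{Decoys do not help (Proof of Lemma~\ref{lem:cut})}\label{sec:proof-cut}

Let $v\in V_\ell$, let key $t$ be open at time $\ell$ with position $a$, and let $x$ be the content of its register in $v$. We say that $t$ is \emph{on time} at $v$ if $h_{J_t}(x)\in I_a$, and \emph{late} at $v$ if $h_{J_t}(x)<\min I_a$. The vertex $v$ is \emph{punctual} if all open keys are on time. It is \emph{late} if some open key is late and all smaller open keys are on time.

Consider an arc $(v,v')$ of a move with source $t$, and suppose that $v$ is punctual or late. The move affects only keys $t$ and $t+1$.

\paragraph{Case 1: The arc lies in the true slot.}
By (R1), each of the keys $t$ and $t+1$ is on time at every endpoint of the arc at which it is open. All other keys are unaffected. So $v'$ is punctual if $v$ is punctual, and $v'$ is late if $v$ is late.

\paragraph{Case 2: The arc lies in a decoy slot.}
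We show that $v'$ is late. If some open key smaller than $t$ is not on time at $v$, then the smallest such key is late. It is unaffected by the move, as are all smaller keys, so $v'$ is late.

Otherwise, all open keys smaller than $t$ are on time at $v$ and at $v'$, and $t$ is on time or late at $v$. Let the move advance $t$ from $a$ to $b$, and let $x$ and $x'$ be the contents of its register in $v$ and $v'$. They lie on a $j$-trajectory with $j\ne J_t$. By (R2),
\[
h_{J_t}(x')<h_{J_t}(x)+2\le\max I_a+2\le\min I_b .
\]
So $t$ is late at $v'$, and $v'$ is late.

\medskip
No key is open at time $0$ or at time $L$. Hence all vertices of $V_0$ are punctual, and no vertex of $V_L$ is late. By (S3), some move has source $k$, and a path as in the lemma must use a decoy slot for that move. By the two cases, the path is late from then on. It therefore cannot end in $V_L$. \qed

\section{Pass and Space Complexity, and the Approximation Gap}\label{sec:passes}

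We now show that a deterministic algorithm with few passes confuses the two cases of Theorem~\ref{thm:gap}.

\begin{lemma}[The adversary]\label{lem:adversary}
Let $n$ be even, let $1\le p\le k/3$, and assume~\eqref{eq:size}. For every deterministic $p$-pass algorithm with $S$ bits of memory, there are two streams of $n$-vertex bipartite graphs on which it ends in the same state. The first graph has a perfect matching, and the second has $\mu\le n/2-n/(40\Delta)$.
\end{lemma}

The adversary keeps a set $\cZ_t\subseteq\Omega_t$ of possible selections for each level that it has not yet fixed. The set $\Omega_t$ is a product with one factor for each row. We call a row \emph{free} if the projection of $\cZ_t$ to its factor has density greater than $e^{-N/P}$.

\begin{lemma}[Any slot of a free row can be made thick]\label{lem:thicken}
Let $\sigma$ be a slot of a free row of level $t$. The players of level $t$ can be given selections from $\cZ_t$ such that $\sigma$ is thick and all other slots of its row are thin.
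\end{lemma}

Consider three consecutive levels $t,t+1,t+2$. For any two values $j_0,j_3\in[K]$, there is a unique sequence $j_0,j_1,j_2,j_3$ in which each value follows the previous one. We call it the \emph{route} from $j_0$ to $j_3$. The route is \emph{free} if the rows $(t,j_0)$, $(t+1,j_1)$, and $(t+2,j_2)$ are free. A value $j_0$ is \emph{promising} for these levels if its routes to more than $K/2$ values are free.

\begin{lemma}[Most values are promising]\label{lem:routes}
Let $p\le k$. If $\cZ_t,\cZ_{t+1},\cZ_{t+2}$ each have density at least $2^{-pPS}$, then at least $3K/4$ values are promising for these three levels.
\end{lemma}

We first derive the main theorem, and then prove the three lemmas.

\subsection{Choice of parameters (Proof of Theorem~\ref{thm:main})}\label{sec:proof-main}

Put $\beta=16(2s+1)\Lambda^2$. Since $\beta=s^{3+o(1)}$, we can fix $s$, depending only on $\eta$, such that $s-1\ge\beta^{1/3-\eta/2}$. Below, $c$ is sufficiently small in terms of $\eta$ and $s$. The assumed range of $\eps$ then forces $n$ to be large.

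\paragraph{The approximation gap.}
Let $D$ be the largest integer with $48\Lambda\beta^D\le1/(20\eps)$. Since $\eps\le c$, we have $D\ge1$. By (S3),
\[
\Delta\le3(2s+1)^D\cdot\Lambda^{2D+1}16^{D+1}=48\Lambda\beta^D\le\frac1{20\eps}.
\]
Hence $n/(40\Delta)\ge\eps n/2$, and $\cA$ must distinguish the two graphs of Lemma~\ref{lem:adversary}.

\paragraph{The number of passes.}
By the maximality of $D$, we have $\beta^D>1/(960\Lambda\beta\eps)$. Therefore
\[
k\ge(s-1)^D\ge(960\Lambda\beta\eps)^{-1/3+\eta/2}\ge3\eps^{-1/3+\eta}.
\]
If $\cA$ makes $p\le\eps^{-1/3+\eta}$ passes, then $p\le k/3$.

\paragraph{The space.}
It remains to check~\eqref{eq:size}. Put $\lambda=\log(1/\eps)$ and $y=c\log n/(\lambda\log\log n)$. The assumptions give $1\le\lambda\le y\le c\log n$ and $S\le n2^y$. Hence the logarithms of $\Delta,q,K,M,P$ are all $O(y)$. Since $R=O_s(\lambda)$, Lemma~\ref{lem:register} gives
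\[
\log W=R\log|X|=O_s(\lambda\,y\log\log n)=O_s(c\log n).
\]
For small $c$, each of $\Delta,q,K,M,P,W$ is thus at most $n^{1/10}$. As $L+1\le\Delta$, we get $B\ge n^{4/5}/4-1\ge4n^{3/10}$, which implies~\eqref{eq:size}.

So Lemma~\ref{lem:adversary} rules out every algorithm with at most $\eps^{-1/3+\eta}$ passes. \qed

\subsection{The adversary (Proof of Lemma~\ref{lem:adversary})}

Put $g=\lfloor N/(2\Delta)\rfloor$. Both graphs have the form $G(H,g)$, padded to $n$ vertices by isolated edges. This is possible because $2(N+g)\le n$ and $n$ is even.

\paragraph{The order of the stream.}
For $1\le i\le p+1$, let $t_i=k-3(p-i)-2$. Then $t_1\ge1$ and $t_{p+1}=k+1$. For $i\le p$, \emph{group $i$} consists of the levels $t_i,t_i+1,t_i+2$. The stream lists the edges of the levels $k,k-1,\dots,t_1$ in this order, and within each level it lists players $1,\dots,P$. It ends with the levels below $t_1$, which will be plain, and with the edges that do not come from arcs of $H$.

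\paragraph{Simulating a level that is not yet fixed.}
Initially, $\cZ_t=\Omega_t$ for $t_1\le t\le k$. Suppose that in some pass the algorithm reaches level $t$ in a known state. For each $Z\in\cZ_t$, let all players hold $Z$, and record the $P$ states of the algorithm after the individual players. There are at most $2^{PS}$ possible records. Choose a most frequent record, remove from $\cZ_t$ all selections that do not produce it, and continue from its last state. We call this \emph{simulating} level $t$. After at most $p$ simulations, $\cZ_t$ has density at least $2^{-pPS}$.

The edges of player $r$ depend only on $r$ and on its own selection. So for any $Z$ that remains in $\cZ_t$, player $r$ holding $Z$ takes the algorithm from the state before the $r$-th entry of the record to that entry. By induction on $r$, we obtain the following property.
\begin{itemize}
\item[($*$)] If the players of level $t$ hold arbitrary, possibly different, members of $\cZ_t$, then for each past simulation of level $t$ they produce its record from its starting state.
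\end{itemize}

\paragraph{The passes.}
For $i=1,\dots,p$, the adversary handles pass $i$ in three steps.
\begin{enumerate}
\item It simulates the levels of groups $p,p-1,\dots,i$ in stream order. The sets $\cZ_t$ of group $i$ never change again.
\item It chooses a value $J_{t_i}$ that is promising for group $i$, as follows.
\begin{itemize}
\item If $i=1$, it takes any promising value, which exists by Lemma~\ref{lem:routes}. It chooses $J_0,\dots,J_{t_1-1}$ arbitrarily and makes the levels below $t_1$ plain.
\item If $i>1$, then $J_{t_{i-1}}$ is promising for group $i-1$, so it has free routes to more than $K/2$ values. At least $3K/4$ values are promising for group $i$. The adversary takes a value $J_{t_i}$ with both properties. The route determines the two intermediate values of $J$. By Lemma~\ref{lem:thicken}, it fixes the selections in group $i-1$ so that its three levels realize $J$.
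\end{itemize}
\item Everything that comes after group $i$ in the stream is now fixed. The adversary runs the algorithm on these edges to finish the pass.
\end{enumerate}

\paragraph{The two streams.}
After pass $p$, choose $J_{k+1}$ such that the route from $J_{t_p}$ to $J_{k+1}$ is free, and fix group $p$ by Lemma~\ref{lem:thicken} in the same way. This defines the first stream. The second stream is the same, except that all players of level $k$ hold one common member of $\cZ_k$.

On both streams, the algorithm passes through the states computed by the adversary. This follows by induction over the passes and the levels. Where a level was already fixed, the adversary used its actual edges. Where a level was simulated, ($*$) applies. The streams differ only in level $k$, which was simulated in all $p$ passes. Hence the final states are equal.

In the first stream, all levels realize $J$. By Theorem~\ref{thm:gap}(i), $\kappa(H)\ge g$, so Lemma~\ref{lem:matching} gives a perfect matching. In the second stream, all slots of level $k$ are thin. By Theorem~\ref{thm:gap}(ii) and Lemma~\ref{lem:matching},
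\[
\frac n2-\mu\ge g-\frac N{4\Delta}\ge\frac N{4\Delta}-1\ge\frac N{5\Delta}\ge\frac n{40\Delta},
\]
where we used $N\ge B\ge20\Delta$. \qed

\subsection{Any slot of a free row can be made thick (Proof of Lemma~\ref{lem:thicken})}

The projection of $\cZ_t$ to the row has density greater than $e^{-N/P}$. By averaging, we can fix the lists of the other slots of the row so that the set $Y$ of choices of lists for $\sigma$ that complete them to a member of this projection has density greater than $e^{-N/P}$. Then $Y^P$ has density greater than $e^{-N}$.

For comparison, let all $P$ players choose all entries of their lists for $\sigma$ independently and uniformly. Fix disjoint sets $U,U'$ that satisfy~\eqref{eq:thick}. Each pair of a player and a list entry produces an arc from $U$ to $U'$ with some probability. These events are independent, and their probabilities sum to
\[
P\sum_{e\in\sigma}m_{\sigma,e}\,\rho_{\sigma,e}(U,U')\ge3N.
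\]
So the probability that none of them occurs is at most $e^{-3N}$. There are at most $3^N$ pairs $U,U'$. Hence $\sigma$ fails to be thick with probability at most $3^Ne^{-3N}<e^{-N}$.

It follows that some member of $Y^P$ makes $\sigma$ thick. Combine each of its $P$ components with the fixed lists of the other slots, and extend the result to a selection in $\cZ_t$. These selections agree on the other slots of the row, so those slots are thin. \qed

\subsection{Most values are promising (Proof of Lemma~\ref{lem:routes})}

We have $p\le\Delta$, $P=48q\Delta^3$, and $N\ge n/8$. By Lemma~\ref{lem:projection}, the number of rows that are not free in each of the three levels is at most
\[
\frac{pPS}{N/P}\le8\cdot48^2\cdot\Delta^7q^2\cdot\frac Sn\le\frac{q^3}{24}=\frac K{24}.
\]
Choose $j_0$ and $j_3$ independently and uniformly. The values $j_0,j_1,j_2$ on their route are substrings of a uniform string of six letters, so each of them is uniform in $[K]$. The route therefore fails to be free with probability at most $3/24=1/8$. For a value $j_0$ that is not promising, it fails with conditional probability at least $1/2$. So at most $K/4$ values are not promising. \qed

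\appendix

\section{Proof of Lemma~\ref{lem:register}}\label{app:register}

Let $\varphi$ be the standard Gaussian density. We use the bound $\Pr[|\xi|>x]\le e^{-x^2/2}$, which holds for $x\ge0$ and every centered Gaussian $\xi$ of variance at most one.

\paragraph{The intervals.}
Put $u=\sqrt{2\ln s}$ and
\[
T_2=[-u,u],\qquad T_3=[u+3,u+4],\qquad T_4=[u+7,u+8],\qquad T_1=-T_3,\qquad T_0=-T_4 .
\]
Let $I_a$ be $T_a$ extended by $1/2$ at both ends. Consecutive intervals $I_a$ are then at distance $2$. Each $T_a$ has Gaussian measure at least $\varphi(u+8)$, and $T_2$ has measure at least $1-1/s$. Set
\[
\Lambda=\lceil2/\varphi(u+8)\rceil=s\cdot e^{O(\sqrt{\log s})}.
\]

\paragraph{The directions.}
Put $\alpha=1/(4(u+8))$ and $m=\lceil4\alpha^{-2}\ln K\rceil$. There are unit vectors $\theta_1,\dots,\theta_K\in\mathbb R^m$ with $|\langle\theta_i,\theta_j\rangle|\le\alpha$ for all $i\ne j$. Indeed, choose them independently and uniformly from $\{\pm1/\sqrt m\}^m$. By Hoeffding's inequality, a given pair fails with probability at most $2e^{-m\alpha^2/2}\le2/K^2$, and there are fewer than $K^2/2$ pairs.

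\paragraph{The set $X$.}
Put $w=\sqrt{2\ln(ms)}$ and $r=w+u+8$. Partition the real line into
\[
Q=\lceil2\sqrt m/\varphi(r+1)\rceil
\]
intervals of equal Gaussian measure. Let $X$ be the resulting partition of $\mathbb R^m$ into $Q^m$ boxes, each of Gaussian measure $1/|X|$. Since $\log Q=O(\log(ms))$, we have $\log|X|=O_s(\log K\log\log K)$.

An interval of the partition that meets $[-r,r]$ has length at most $1/(2\sqrt m)$. Otherwise its part inside $[-r-1,r+1]$ would have measure greater than $1/Q$. Hence every box that meets $[-r,r]^m$ has diameter at most $1/2$. Fix a point $\bar x$ in each box $x$, and define $h_j(x)=\langle\bar x,\theta_j\rangle$.

\paragraph{The trajectories.}
Let $z$ be a standard Gaussian vector in the hyperplane orthogonal to $\theta_j$, conditioned on $\|z\|_\infty\le w$. This event has probability at least $1-me^{-w^2/2}=1-1/s$. Independently, for each $a$, let $\tau_a$ be a standard Gaussian conditioned to lie in $T_a$. Put $y_a=z+\tau_a\theta_j$, and let $x_a$ be the box containing $y_a$. The point $y_a$ lies in $[-r,r]^m$, so for every $i$,
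\[
|h_i(x_a)-\langle y_a,\theta_i\rangle|\le1/2 .
\]

Since $\langle y_a,\theta_j\rangle=\tau_a\in T_a$, this gives (R1). For $i\ne j$, it gives
\[
|h_i(x_a)-h_i(x_b)|\le\alpha|\tau_a-\tau_b|+1\le3/2,
\]
which is (R2). Finally, $y_a$ is a standard Gaussian vector in $\mathbb R^m$ conditioned on an event of probability at least $(1-1/s)\varphi(u+8)\ge1/\Lambda$. For $a=2$, this event has probability at least $(1-1/s)^2$. Each box has Gaussian measure $1/|X|$, so (R3) follows. \qed

\end{document}
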